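\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
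\newcommand{\OmZ}{\Omega^1_Z}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Curv}{Curv}
\DeclareMathOperator{\Fl}{Fl}

\title[Debarre's vanishing conjecture and jet differentials]{Debarre's vanishing conjecture and the amplitude of jet differentials on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complete intersections, symmetric differentials, invariant jet differentials, $q$-ample bundles, punctual Hilbert schemes, Debarre's conjectures}

\begin{document}

\begin{abstract}
Debarre conjectured in 2005 that, on a general complete intersection $Z\subset\PP^N$ of codimension $c$ and high multidegree, the large symmetric powers of the cotangent bundle have cohomology only in degree $\max\{N-2c,0\}$. We prove this in every codimension, for degrees at least $80cN$. For each fixed value of $N-2c\ge0$, the quadratic order of this bound is optimal. We prove the corresponding statements for Schur powers and for Wronskian jet differentials of every order.

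We also determine how far from ample any bundle of covariant tensors or of jet differentials is on a general $Z$ of sufficiently high multidegree. For $q\ge0$, it is $q$-ample if and only if $q\ge\dim Z-\rho c$, where $\rho$ is the least number of rows of an irreducible quotient.
\end{abstract}

\maketitle

\section{Genesis}

Diverio \cite{Div26} has recently shown that the bundles $E_{3,5p}T^*_X$ of invariant jet differentials are never ample on a smooth hypersurface $X\subset\PP^4$, contrary to what he had conjectured with Trapani \cite{DT10}. The reason is that they have an irreducible quotient whose Young diagram has only two rows. This raises two questions. By how much does such a bundle fail to be ample? And can anything other than a quotient with few rows stand in the way?

Serre's criterion suggests measuring the failure by the highest degree in which the symmetric powers keep some cohomology. For the cotangent bundle itself, the first question is then an old one. The paper in which Debarre states his ampleness conjecture contains a second, more general conjecture, which predicts this degree in every codimension. The ampleness conjecture concerns $c\ge N/2$ and has been a theorem for ten years. To our knowledge the second one has remained open for all $2\le c<N/2$.

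We prove it here. The proof applies to finite subschemes of any length, not only to tangent vectors, and for this reason it answers both questions for all bundles of tensors and of jets at once.

\section{Statement, conventions, and the conjecture}

After fixing the language, we recall the conjecture and the cases already known, and state the results. The last subsection separates the new arguments from the borrowed ones.

\subsection{Conventions}\label{sec:conventions}
We work over $\CC$, and varieties are irreducible. The letter $Z$ denotes a smooth complete intersection in $\PP^N$ of hypersurfaces of degrees $d_1,\dots,d_c\ge2$, with $c\ge1$ and $n=\dim Z=N-c\ge1$. \emph{General} refers to a nonempty Zariski open set of equations. We write $h$ for the hyperplane class of $\PP^N$ and for all its pull-backs, and we often use additive notation for line bundles. The projective bundle $\PP(E)$ parametrises quotients of rank one.

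Let $q\ge0$. A line bundle $L$ on a projective scheme $P$ is \emph{$q$-ample} if, for every coherent sheaf $\cF$,
\[
H^i(P,\cF\otimes L^{\otimes r})=0\qquad\text{for }i>q\text{ and }r\gg0
\]
\cite{DPS96,Tot13}. Unlike Sommese's notion, used in \cite{Deb05}, this does not require semiampleness. A vector bundle $E$ is $q$-ample if $\cO_{\PP(E)}(1)$ is, and its \emph{amplitude} $\amp E$ is the least such $q$. Thus $E$ is ample exactly when $\amp E=0$. Clearly $q$-ampleness is preserved by restriction to closed subschemes, and hence by passing to quotient bundles.

We write $\Gamma^\lambda$ for the Schur functor of a partition $\lambda$, and $|\lambda|$ for the sum of its parts. Its \emph{rows} are its nonzero parts. The Green--Griffiths bundle $E^{GG}_{k,m}T^*_X$ of a smooth variety $X$ consists of the polynomials of weight $m$ in the derivatives $f',\dots,f^{(k)}$ of a germ of curve, where $f^{(j)}$ has weight $j$. The subbundle $E_{k,m}T^*_X$ consists of those which a reparametrisation $\varphi$ multiplies by $\varphi'(0)^m$ \cite{Dem97}.

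Let $\cJ^k_X$ be the bundle with fibres $\fm_x/\fm_x^{k+1}$. The Wronskian
\[
y_1\wedge\dots\wedge y_k\longmapsto\det\big((y_i\circ f)^{(j)}(0)\big)_{1\le i,j\le k}
\]
maps $\Lambda^k\cJ^k_X$ to $E_{k,k(k+1)/2}T^*_X$. We denote by
\[
\cW_{k,r}\subset E_{k,\,rk(k+1)/2}T^*_X
\]
the subbundle spanned by the products of $r$ Wronskians. For instance, $\cW_{1,r}=\Sym^r\Omega^1_X$.

All these are \emph{natural bundles}, in the following sense. Fix $n$ and $\kappa\ge1$. Let $\MM$ be the monoid of $\kappa$-jets of maps $(\CC^n,0)\to(\CC^n,0)$. Its group of units $\GG=\GL_n\ltimes U$ is dense in it, and $U$ is unipotent. A natural bundle $E$ in dimension $n$ is given by a nonzero finite-dimensional vector space $E_0$ with a linear right action $P\mapsto\phi^*P$ of $\MM$ which is polynomial in $\phi$. Changes of coordinates then define a vector bundle $E_X$ on every smooth $n$-fold $X$. The group $U$ acts trivially on an irreducible module, so the irreducible natural bundles are the $\Gamma^\lambda\Omega^1$. We set
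\[
\rho(E)=\min\{\text{number of rows of }\lambda:\ \Gamma^\lambda\Omega^1\text{ is an irreducible quotient of }E\},
\]
where quotients are taken as $\GG$-modules. This number depends on $E_0$ only.

\subsection{The conjecture}
We quote it with the numbering of the arXiv version of Debarre's paper.

\begin{conjecture}[{Debarre, \cite[Conj.~23]{Deb05}}]\label{conj}
Let $Z\subset\PP^N$ be the intersection of $c$ general hypersurfaces of sufficiently high degrees, and let $m$ be an integer. Then, for $r\gg0$,
\[
H^i\big(Z,(\Sym^r\OmZ)(m)\big)=0\qquad\text{unless }i=\max\{N-2c,0\}.
\]
\end{conjecture}

The vanishing for $i<N-2c$ is due to Schneider \cite{Sch92}, and the vanishing for $i=n$ follows from a theorem of Demailly; see \cite[Remarks~24]{Deb05}. These two results settle the case $c=1$. For $2c\ge N$ the conjecture says that $\OmZ$ is ample, which was proved by Brotbek--Darondeau \cite{BD18} and by Xie \cite{Xie18}. In the remaining range, the groups of degree $N-2c<i<N-c$ are at issue. The first of them is $H^2$ on a threefold in $\PP^5$.

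\subsection{Perspective: Schur powers, jets and degrees}
Br\"uckmann and Rackwitz \cite{BR90} showed that $\Gamma^\lambda\OmZ$ has no sections if $\lambda$ has $k\ge1$ rows and $kc<n$. Diverio \cite{Div08} deduced the same for jet differentials of order $k$. Brotbek \cite{Bro16} and Etesse \cite{Ete22} described higher cohomology groups of symmetric powers in terms of the equations of $Z$.

When $kc\ge n$ and $Z$ is general of high multidegree, Etesse \cite{Ete21} proved that $\Gamma^\lambda\OmZ$ is ample. In the same range Deng \cite{Den20} proved that $Z$ is almost $k$-jet ample, using the Wronskians of \cite{Bro17}. These proofs, like those of \cite{BD18,Xie18}, deform equations of Fermat type, and their degree bounds are at least exponential in $N$. For the cotangent bundle, Coskun and Riedl \cite{CR20} obtained polynomial bounds when $c$ is at least about $2n$.

\subsection{Main results}

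\begin{theorem}\label{thm:main}
Let $Z$ be general, with all degrees at least $80cN$, and put $q=\max\{N-2c,0\}$. Then $\amp\OmZ=q$, and for every vector bundle $F$ on $Z$,
\[
H^i(Z,\Sym^r\OmZ\otimes F)=0\qquad\text{for }i\ne q\text{ and }r\gg0.
\]
In particular Conjecture~\ref{conj} holds.
\end{theorem}

For each fixed value of $N-2c\ge0$, degrees of order $N^2$ are necessary (Proposition~\ref{prop:optimal}). The theorem is the case $k=1$ of both parts of the next one, as far as the vanishing is concerned.

\begin{theorem}\label{thm:higher}
Let $k\ge1$ and $q=\max\{n-kc,0\}$, and let $Z$ be general.
\begin{enumerate}
\item Suppose that $\lambda$ has $k\le n$ rows and that all degrees are at least $10(k+1)^2(1+|\lambda|/\lambda_k)\,cN$. Then for every vector bundle $F$,
\[
H^i(Z,\Gamma^{r\lambda}\OmZ\otimes F)=0\qquad\text{for }i\ne q\text{ and }r\gg0.
\]
\item Suppose that all degrees are at least $5(k+1)^4cN$. Then for every vector bundle $F$,
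\[
H^i(Z,\cW_{k,r}\otimes F)=0\qquad\text{for }i\ne q\text{ and }r\gg0.
\]
\end{enumerate}
\end{theorem}

Each additional derivative thus lowers the cohomological degree by $c$. It reaches zero exactly at the Diverio--Trapani threshold $k\ge N/c-1$.

\begin{theorem}\label{thm:natural}
Let $E$ be a natural bundle in dimension $n$ with $\rho(E)\ge1$. There is an integer $d_0=d_0(E,N)$ such that, for general $Z$ with all degrees at least $d_0$,
\[
\amp E_Z=\max\{n-\rho(E)\,c,\ 0\}.
\]
\end{theorem}

So quotients with few rows are the only obstruction, not just to ampleness but to $q$-ampleness for every $q$. For the bundles of orders two and three considered in \cite{Div26} we obtain the following.

\begin{corollary}\label{cor:jets}
Let $n\ge2$ and $q=\max\{n-2c,0\}$, and let $Z$ be general.
\begin{enumerate}
\item If the degrees are large in terms of $N$ and $p\ge1$, then $E_{3,5p}T^*_Z$ has amplitude $q$.
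\item If the degrees are large in terms of $N$, then for $k\in\{2,3\}$, for every vector bundle $F$ and for $m\gg0$,
\[
H^i(Z,E_{k,m}T^*_Z\otimes F)=0\qquad\text{unless }n-kc\le i\le q.
\]
\end{enumerate}
\end{corollary}

On a general threefold of large degree in $\PP^4$, Diverio's counterexamples therefore have amplitude exactly one. Moreover the group $H^2(Z,E_{3,m}T^*_Z)$, which Rousseau \cite{Rou06b} had to estimate in order to produce jet differentials, vanishes there for $m\gg0$.

\subsection{Organisation}
Section~\ref{sec:zero} proves an ampleness criterion on the zero locus of a general section of a vector bundle. Section~\ref{sec:fat} applies it to the finite subschemes of $Z$ supported at one point. Section~\ref{sec:vanishing} contains two vanishing lemmas. Theorems~\ref{thm:main} and~\ref{thm:higher} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:natural} and Corollary~\ref{cor:jets} in Section~\ref{sec:natural}. Section~\ref{sec:final} discusses the hypotheses.

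\subsection{What is new and what is not}
The two lemmas of Section~\ref{sec:vanishing} are essentially known. The first adapts K\"uronya's restriction theorem \cite{Kur13}, and the second goes back to \cite{BR90,Sch92,Bro16}. Siu's bigness criterion was applied to jet bundles of hypersurfaces and complete intersections in \cite{Div08,Bro14}. The global generation of a twisted kernel bundle is the starting point of the variational method of Clemens, Ein and Voisin \cite{Ein88,Voi96}. The idea of controlling a base locus on a universal complete intersection comes from \cite{BD18}. For Wronskians as Pl\"ucker coordinates of curvilinear schemes, see \cite{BK12,Bro17}.

We add two things. The first is Theorem~\ref{thm:zero}, where the kernel bundle is used to constrain the classes of \emph{all} subvarieties of small codimension in the universal family. It shows that $\OmZ$, including its conormal directions to the section, is ample on a linear section of $Z$ of dimension $\min\{c,n\}$. The second is Lemma~\ref{lem:support}, which attaches a finite scheme to every linear form on a natural bundle. We use no special equations, and none of the ampleness theorems quoted above.

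\section{Ampleness on a general zero locus}\label{sec:zero}

This section contains the main estimate. We shall not try to understand the subvarieties of an individual zero locus. Instead we work on the universal zero locus, which is a projective bundle, so that its effective cycles are accessible.

\subsection{The criterion}
Let $B$ be a projective variety, possibly singular, and let $\delta\ge\max\{\dim B,1\}$ be an integer. Let $x\colon B\to\PP^N$ be a morphism. Let $G$ be a globally generated bundle of rank $g\ge1$ on $B$ such that $L=\det G$ is ample. Finally, let $V$ be a finite-dimensional vector space and
\[
0\longrightarrow M\longrightarrow V\otimes\cO_B\longrightarrow\cE\longrightarrow0
\]
an exact sequence of vector bundles.

\begin{theorem}\label{thm:zero}
Assume that
\begin{enumerate}
\item[(Z1)] $M\otimes L$ is globally generated;
\item[(Z2)] $\cE$ has rank $e=cg$ and the same Chern classes as $\bigoplus_{\alpha=1}^cG(t_\alpha h)$, for some integers $t_\alpha\ge t>0$;
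\item[(Z3)] $\dim x(B)\le e$.
\end{enumerate}
Let $a$ be a rational number with
\[
0\le a\le\frac{t}{(4g+2)\,c\,\delta}.
\]
Then $L-ah$ is ample on the zero locus of the section of $\cE$ defined by a general element of $V$.
\end{theorem}

\begin{example}
Let $x$ be the first projection of $B=\PP^1\times\PP^m$, and take $G=\cO(1,1)$, $\cE=\cO(t+1,1)$ and $V=H^0(B,\cE)$. A general zero locus is the projectivisation of a bundle of rank $m$ and degree $t+1$ on $\PP^1$. Hence $L-ah$ can be ample on it only if $a<1+(t+1)/m$, while the theorem allows $a=t/(6m+6)$. The factor $\delta$ in the statement is therefore needed.
\end{example}

Write $\dim V=D+1$. We may add to $V$ a summand mapping to zero in $\cE$. This does not affect the conclusion, nor (Z1), because $L$ is globally generated. So $D$ may be taken as large as we wish, and in particular we assume $\rk M>\delta$.

Let $\PP^D$ be the space of lines in $V$, with hyperplane class $\zeta$. The universal zero locus $\cU\subset B\times\PP^D$ is the bundle of lines in $M$. Let $p\colon\cU\to B$ be its projection. For every cycle $w$ on $B$, the class of $p^*w$ in $B\times\PP^D$ is
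\begin{equation}\label{eq:Pi}
\Pi\cap[w\times\PP^D],\qquad\text{where }\ \Pi=c_e\big(\cE\boxtimes\cO_{\PP^D}(1)\big).
\end{equation}

\subsection{Effective cycles}
A class in a Chow group is called \emph{effective} if it is represented by a cycle with nonnegative coefficients. The zero class is allowed.

\begin{lemma}\label{lem:cycles}
\leavevmode
\begin{enumerate}
\item Let $\eta$ be the hyperplane class of $\PP^m$. A class of codimension $l\le m$ on $B\times\PP^m$ can be written uniquely as $\sum_{j=0}^l\eta^j\cap[z_j\times\PP^m]$. If it is effective, so are the classes $z_j$ on $B$.
\item If $Y\subset\cU$ is a subvariety of codimension $l\le\delta$, then
\[
[Y]=\sum_{j=0}^l(\zeta-L)^j\cap p^*w_j ,
\]
where $w_j$ is an effective class of codimension $l-j$ on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion is the projective bundle theorem \cite[Thm.~3.3]{Ful98}. One recovers $z_j$ by cutting with $m-j$ general hyperplanes of $\PP^m$ and pushing forward to $B$. Both operations preserve effectivity.

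(2) The projective bundle theorem for $M\otimes L$ gives an expression of the stated form. It remains to see that the $w_j$ are effective. By (Z1) there is a surjection $(L^{-1})^{\oplus(m+1)}\to M$, and $m\ge\delta$. The bundle of lines in its source is $B\times\PP^m$. Linear projection defines a flat morphism $\mu\colon O\to\cU$ on the complement $O\subset B\times\PP^m$ of the projectivised kernel, and $\mu^*\zeta=\eta+L$. Thus
\[
[\mu^{-1}Y]=\sum_j\eta^j\cap[w_j\times\PP^m]\qquad\text{on }O.
\]
The complement of $O$ is empty or has codimension $\rk M>l$. The same identity therefore holds on $B\times\PP^m$ for the closure of $\mu^{-1}Y$, and (1) applies.
\end{proof}

\subsection{A polarisation for which \texorpdfstring{$\zeta-L$}{zeta-L} counts as positive}
The class $\zeta-L$ is not nef. We now choose a polarisation of $B\times\PP^D$ for which it nevertheless behaves like a nef class in bounded codimension. Put
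\[
\beta=4\delta,\qquad b=D/\beta,\qquad A=L+b\zeta,\qquad\sigma=L+g\zeta .
\]
The rational class $A$ is ample. For a class $\omega$ of dimension $\nu$ on $B\times\PP^D$, define its normalised degree by
\[
\langle\omega\rangle=\frac{D!}{b^D}\cdot\frac{A^\nu\cdot\omega}{\nu!}.
\]

\begin{lemma}\label{lem:numerical}
If $D$ is large enough, there is a constant $0<K<(4g+2)\delta$ with the following property. For every effective class $\omega$ of codimension at most $\delta+e+1$ on $B\times\PP^D$, and for $0\le j\le\delta$,
\[
\langle(\zeta-L)^j\omega\rangle\ge0\qquad\text{and}\qquad
\langle\sigma(\zeta-L)^j\omega\rangle\le K\,\langle(\zeta-L)^j\omega\rangle .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cycles}(1) we may assume that $\omega=\zeta^i\cap[z\times\PP^D]$, where $i\le\delta+e+1$ and $z\subset B$ is a subvariety of dimension $s\le\delta$. Expanding the powers of $A$ and of $\zeta-L$ gives
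\[
\langle(\zeta-L)^j\omega\rangle=\frac{L^s\cdot z}{s!}\,\gamma(i,j,s),
\]
where
\[
\gamma(i,j,s)=\sum_{l}(-1)^l\binom jl\binom sl\,l!\;\frac{D!}{(D-i-j+l)!\;b^{\,i+j-l}} .
\]
Applying the same formula to $L\omega$ and to $\zeta\omega$, we find
\[
\langle\sigma(\zeta-L)^j\omega\rangle=\frac{L^s\cdot z}{s!}\big(s\,\gamma(i,j,s-1)+g\,\gamma(i+1,j,s)\big),
\]
the first term being absent if $s=0$.

When $D\to\infty$, the number $\gamma(i,j,s)$ tends to $\beta^{i+j}C(j,s)$, where
\[
C(j,s)=\sum_l(-1)^l\binom jl\binom sl\,l!\,\beta^{-l}
\]
is a Charlier polynomial. It is symmetric in $j$ and $s$, it equals $1$ if $js=0$, and Pascal's rule gives
\[
C(j,s)=C(j,s-1)-\frac j\beta\,C(j-1,s-1)\qquad(j,s\ge1).
\]
We claim that, for $0\le j\le\delta$ and $1\le s\le\delta$,
\begin{equation}\label{eq:charlier}
C(j,s)>\tfrac12\,C(j,s-1)>0 .
\end{equation}
This is clear for $j=0$, and we argue by induction on $j+s$. If $j\ge1$, symmetry and the induction hypothesis give $0<C(j-1,s-1)<2C(j,s-1)$. Hence
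\[
C(j,s)>(1-2j/\beta)\,C(j,s-1)\ge\tfrac12\,C(j,s-1),
\]
which proves the claim.

By \eqref{eq:charlier}, $\gamma(i,j,s)$ has a positive limit, and the ratio
\[
\frac{s\,\gamma(i,j,s-1)+g\,\gamma(i+1,j,s)}{\gamma(i,j,s)}
\]
has a limit strictly smaller than $2\delta+g\beta=(4g+2)\delta$. These numbers do not depend on $z$, and only finitely many triples $(i,j,s)$ occur. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}
Fix $D$ and $K$ as in Lemma~\ref{lem:numerical}.

\emph{Step 1: an inequality between Chern classes.}
For two homogeneous polynomials in Chern classes on $B\times\PP^D$, write $\Theta\preceq\Theta'$ if $\Theta'-\Theta$ takes effective classes to effective classes. The bundle $G'=G\boxtimes\cO_{\PP^D}(1)$ is globally generated, and $c_1(G')=\sigma$. For $i\ge1$, both $c_i(G')$ and $c_1(G')c_{i-1}(G')-c_i(G')$ are either zero or pulled back from Schubert classes on a Grassmannian. By Kleiman's transversality theorem (see also \cite[\S12.1]{Ful98}),
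\begin{equation}\label{eq:schubert}
0\preceq c_i(G')\preceq\sigma\,c_{i-1}(G').
\end{equation}
By (Z2), $\Pi$ is the sum of the terms
\[
\Pi_{\mathbf m}=\prod_{\alpha=1}^c c_{g-m_\alpha}(G')\,(t_\alpha h)^{m_\alpha}\succeq0,\qquad\mathbf m\in\{0,\dots,g\}^c .
\]
If $\mathbf m=(g,\dots,g)$, then $h\,\Pi_{\mathbf m}=0$, because $h^{e+1}=0$ by (Z3). For any other $\mathbf m$, choose $\alpha$ with $m_\alpha<g$ and let $\mathbf m'$ be obtained by increasing $m_\alpha$ by one. Then \eqref{eq:schubert} gives $t\,h\,\Pi_{\mathbf m}\preceq\sigma\,\Pi_{\mathbf m'}$. Each $\mathbf m'$ arises at most $c$ times, so
\begin{equation}\label{eq:key}
t\,h\,\Pi\preceq c\,\sigma\,\Pi .
\end{equation}

\emph{Step 2: bigness on subvarieties of small codimension.}
Let $Y\subset\cU$ be a subvariety of codimension at most $\delta$, and let $\nu=\dim Y$. By Lemma~\ref{lem:cycles}(2) and \eqref{eq:Pi}, its class in $B\times\PP^D$ is
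\[
[Y]=\sum_j(\zeta-L)^j\omega_j,\qquad\omega_j=\Pi\cap[w_j\times\PP^D].
\]
Each $\omega_j$ is effective, of codimension at most $\delta+e$. The class $(c\sigma-th)\omega_j$ is effective by \eqref{eq:key}. The two inequalities of Lemma~\ref{lem:numerical} now give
\[
t\,\langle h(\zeta-L)^j\omega_j\rangle\le c\,\langle\sigma(\zeta-L)^j\omega_j\rangle\le cK\,\langle(\zeta-L)^j\omega_j\rangle .
\]
Summing over $j$, we obtain $t\langle h[Y]\rangle\le cK\langle[Y]\rangle$, that is,
\[
\nu\,(A^{\nu-1}\cdot h\cdot Y)\le\frac{cK}{t}\,(A^\nu\cdot Y).
\]
Since $K<(4g+2)\delta$, we can fix a rational number $a'$ with $a<a'<t/(cK)$. As $A^\nu\cdot Y>0$, we have $A^\nu\cdot Y>\nu\,(A^{\nu-1}\cdot a'h\cdot Y)$. Both $A$ and $h$ are nef, so Siu's criterion \cite[Thm.~2.2.15]{Laz04} shows that $A-a'h$ is big on $Y$.

\emph{Step 3: the general fibre.}
Let $\Sigma\subset\cU$ be the Zariski closure of the union of all irreducible curves on which $A-a'h$ has negative degree. Every irreducible component of $\Sigma$ is itself the closure of a union of such curves. By Kodaira's lemma, $A-a'h$ is not big on such a component. By Step~2, the components of $\Sigma$ have codimension greater than $\delta$ in $\cU$. Since $\dim\cU\le\delta+D-e$, it follows that $\dim\Sigma<D$.

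A general fibre of $\cU\to\PP^D$ therefore misses $\Sigma$. On such a fibre $\zeta$ is trivial, so $L-a'h$ is nef. Since $L$ is ample and $0\le a<a'$, the class $L-ah$ is ample there.\qed

\section{Fat points on a general complete intersection}\label{sec:fat}

A finite subscheme of $\PP^N$ lies in $Z$ when the equations of $Z$ vanish on it. This is a condition of the kind treated by Theorem~\ref{thm:zero}, and we now check the hypotheses.

By a \emph{family of fat points of length $k+1$}, where $k\ge1$, we mean a projective variety $B$ with an injective morphism to $\PP^N\times\Hilb^{k+1}(\PP^N)$ whose image consists of pairs $(x,S)$ with $S$ supported at $x$. It comes with a morphism $x\colon B\to\PP^N$ and with a vector bundle $\cQ$ of rank $k$, whose fibres are $\fm_x/I_S$. We put
\[
u=c_1(\cQ),\qquad B_Z=\{(x,S)\in B:\ S\subset Z\}.
\]

Let $s\ge1$ be an integer such that every $S$ in the family imposes independent conditions on forms of degree $s-1$. Equivalently, all the ideal sheaves $I_S$ are $s$-regular. One can always take $s=k+1$. One can take $s=2$ if $\fm_x^2\subset I_S$ throughout the family.

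\begin{theorem}\label{thm:fat}
Let $B$ be such a family, with $\dim x(B)\le(k+1)c$, and let $\delta\ge\max\{\dim B,1\}$ be an integer. Let $a\ge0$ be rational. If $Z$ is general and all its degrees are at least
\[
s+(4k+6)\,c\,\delta\,\big(a+s(k+1)\big),
\]
then $u-ah$ is ample on $B_Z$.
\end{theorem}

\begin{proof}
Let $\cS\subset B\times\PP^N$ be the universal subscheme. Let $G_d$ be the direct image on $B$ of $\cO_{\PP^N}(d)|_\cS$. It is a vector bundle of rank $g=k+1$, and $G_0=\cO_B\oplus\cQ$.

We first show that $G_d$ has the same Chern classes as $G_0(dh)$. The scheme $\cS$ is a thickening of the graph of $x$, with nilpotent ideal $\cQ$. The line bundle $x^*\cO(-d)\boxtimes\cO(d)$ is trivial on the graph. On $\cS$ it is therefore given by a cocycle $\exp(n_{ij})$, with $n_{ij}$ local sections of $\cQ$. The cocycle $\exp(\tau n_{ij})$ defines a line bundle on $\cS\times\mathbb A^1$. Its direct image on $B\times\mathbb A^1$ restricts to $G_0$ at $\tau=0$ and to $G_d(-dh)$ at $\tau=1$, which proves the assertion.

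Let $V_d=H^0(\PP^N,\cO(d))$. For $d\ge s$ we have an exact sequence
\[
0\longrightarrow M_d\longrightarrow V_d\otimes\cO_B\longrightarrow G_d\longrightarrow0 .
\]
By regularity \cite[Thm.~1.8.3]{Laz04}, the multiplication $M_s\otimes V_{d-s}\to M_d$ is surjective, and each $S$ is cut out by forms of degree $s$. The map from $B$ to a Grassmannian defined by $G=G_s$ is thus injective. Hence
\[
L=\det G,\qquad\text{of class }\ u+s(k+1)h,
\]
is ample. Cramer's rule gives a surjection $\Lambda^{g+1}V_s\otimes\cO_B\to M_s\otimes L$. Consequently $M_d\otimes L$ is globally generated for every $d\ge s$.

Now take $V=\bigoplus_\alpha V_{d_\alpha}$ and $\cE=\bigoplus_\alpha G_{d_\alpha}$. We have verified (Z1), and (Z2) with $t_\alpha=d_\alpha-s$. Condition (Z3) is our hypothesis on $x(B)$. The zero locus of the section defined by the equations of $Z$ is $B_Z$. It remains to apply Theorem~\ref{thm:zero} with $a+s(k+1)$ in place of $a$.
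\end{proof}

Only the \emph{support} of $S$ is confined to a subvariety of dimension $(k+1)c$. The scheme $S$ itself may point in any direction of $\PP^N$. This is what makes the theorem useful in small codimension.

\section{Vanishing}\label{sec:vanishing}

Two lemmas will bound the cohomology, one from above and one from below. The first is a relative form of \cite[Thm.~1.1]{Kur13}.

\begin{lemma}\label{lem:upper}
Let $\pi\colon P\to\PP^N$ be a morphism from a projective scheme, and let $\Lambda\subset\PP^N$ be a linear subspace of codimension $q$. If a line bundle $L$ on $P$ is $\pi$-ample and is ample on $\pi^{-1}(\Lambda)$, then it is $q$-ample.
\end{lemma}

\begin{proof}
We prove by induction on $q$ that, for every coherent sheaf $\cF$, there is $r_0$ such that
\[
H^i\big(P,\cF(rL+th)\big)=0\qquad\text{for all }i>q,\ r\ge r_0,\ t\ge0 .
\]
For $q=0$ this is Fujita's vanishing theorem \cite[Thm.~1.4.35]{Laz04}.

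If $q>0$, choose a nonzero linear form $y$ vanishing on $\Lambda$. The kernel and cokernel of $y\colon\cF\to\cF(h)$ are coherent sheaves on $\pi^{-1}(\{y=0\})$. By induction, their twists by $rL+th$ have no cohomology in degrees $\ge q$, for all large $r$ and uniformly in $t\ge0$. For such $r$ and for $i>q$, the maps
\[
H^i\big(P,\cF(rL+th)\big)\longrightarrow H^i\big(P,\cF(rL+(t+1)h)\big),\qquad t\ge0,
\]
are therefore injective. For large $r$ the higher direct images of $\cF(rL)$ under $\pi$ also vanish. For each fixed large $r$, the groups above are then zero for $t\gg0$, by Serre's theorem on $\PP^N$. By injectivity they are zero for all $t\ge0$.
\end{proof}

The second lemma needs no genericity. Its first part is in \cite{Bro16}, after \cite{BR90,Sch92}; we include the short proof.

\begin{lemma}\label{lem:lower}
Let $Z$ be any smooth complete intersection, let $k\ge1$ and $i<n-kc$, and let $F$ be a vector bundle on $Z$.
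\begin{enumerate}
\item $H^i\big(Z,(\Sym^{l_1}\OmZ\otimes\dots\otimes\Sym^{l_k}\OmZ)(a)\big)=0$ if $a<l_1+\dots+l_k-k$.
\item $H^i(Z,\Gamma^\mu\OmZ\otimes F)=0$ if $\mu$ has at most $k$ rows and $|\mu|$ is large enough.
\item For $m\gg0$, $H^i(Z,E_Z\otimes F)=0$ for every natural subbundle $E$ of $E^{GG}_{k,m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bundle $\OmZ$ is the only cohomology sheaf of the complex
\[
\textstyle\bigoplus_\alpha\cO_Z(-d_\alpha)\longrightarrow\cO_Z(-1)^{\oplus(N+1)}\longrightarrow\cO_Z
\]
placed in degrees $-1,0,1$. The $l$-th symmetric power of this complex is quasi-isomorphic to $\Sym^l\OmZ$. It lives in degrees $\ge-c$, and its terms are sums of line bundles $\cO_Z(-j)$ with $j\ge l-1$. The bundle in (1) is thus quasi-isomorphic to a complex in degrees $\ge-kc$ whose terms are sums of negative line bundles. These have cohomology only in degree $n$, and the assertion follows.

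(2) Dualising a resolution of $F^*$, we get an exact sequence $0\to F\to F^0\to F^1\to\cdots$ in which each $F^j$ is a finite sum of line bundles $\cO_Z(a)$. Only $F^0,\dots,F^i$ matter for $H^i$. Since $\Gamma^\mu$ is a direct summand of $\Sym^{\mu_1}\otimes\dots\otimes\Sym^{\mu_k}$, we conclude by (1).

(3) As a $\GL_n$-module, the fibre of $E^{GG}_{k,m}$ is the sum of the products $\Sym^{l_1}\otimes\dots\otimes\Sym^{l_k}$ with $\sum_jjl_j=m$. By Pieri's rule, a composition series of $E$ has factors $\Gamma^\mu\Omega^1$ with at most $k$ rows and $|\mu|\ge m/k$. Apply (2) to each of them.
\end{proof}

Let $\lambda$ have $k$ rows, with $1\le k\le n$. Let $\pi\colon\Fl_\lambda\to Z$ be the bundle of flags of quotients $Q_i$ of $\OmZ$, of those ranks $i$ for which $\lambda_i>\lambda_{i+1}$. Put
\[
L_\lambda=\sum_i(\lambda_i-\lambda_{i+1})\det Q_i .
\]
By the Borel--Weil--Bott theorem, $R\pi_*(rL_\lambda)=\Gamma^{r\lambda}\OmZ$ for $r\ge0$. Moreover $L_\lambda$ is the restriction of $\cO(1)$ under a closed embedding $\Fl_\lambda\subset\PP(\Gamma^\lambda\OmZ)$.

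\begin{proposition}\label{prop:lower}
On every smooth complete intersection $Z$, one has $\amp\Gamma^\lambda\OmZ\ge n-kc$.
\end{proposition}

\begin{proof}
Suppose not. Then $L_\lambda$ is $q$-ample for some $q<n-kc$. Together with Lemma~\ref{lem:lower}(2), this shows that for each fixed $t$ the line bundle $rL_\lambda+th$ has no cohomology at all when $r\gg0$. The polynomial $\chi(\Fl_\lambda,rL_\lambda+th)$ in $(r,t)$ then vanishes identically. This is impossible, because $L_\lambda+th$ is ample for large $t$.
\end{proof}

\section{Symmetric powers, Schur powers and Wronskians}\label{sec:proofs}

The three proofs in this section follow one pattern. Theorem~\ref{thm:fat} gives ampleness over a linear section, and the lemmas of Section~\ref{sec:vanishing} leave a single degree for the cohomology. Given $k$, we fix a linear subspace $\Lambda\subset\PP^N$ of dimension $\min\{N,(k+1)c\}$. Its codimension is $q=\max\{n-kc,0\}$.

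\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=1$ and $B=\PP(\Omega^1_{\PP^N}|_\Lambda)$, the family of all fat points of length two supported on $\Lambda$. Then $u$ is the tautological class, and $B_Z=\PP(\OmZ|_{Z\cap\Lambda})$. Apply Theorem~\ref{thm:fat} with $s=2$, $\delta=2N-1$ and $a=0$. The required degree is
\[
2+40c(2N-1)\le80cN .
\]
Thus $\OmZ|_{Z\cap\Lambda}$ is ample. By Lemma~\ref{lem:upper}, $\OmZ$ is $q$-ample, which gives the vanishing for $i>q$. Lemma~\ref{lem:lower}(2) gives it for $i<q$, and Proposition~\ref{prop:lower} shows that the amplitude is exactly $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
In both cases the vanishing for $i<q$ is contained in Lemma~\ref{lem:lower}. For $i>q$ we use Theorem~\ref{thm:fat} with $\delta=(k+1)N-1$, and the estimate $4k+6\le5(k+1)$.

(1) Let $B$ be the Grassmann bundle of rank $k$ quotients of $\Omega^1_{\PP^N}|_\Lambda$. It parametrises the fat points of length $k+1$ with $x\in\Lambda$ and $\fm_x^2\subset I_S$. Its dimension is at most $N+k(N-k)\le\delta$. Take $s=2$ and $a=2|\lambda|/\lambda_k-2k\ge0$. Then
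\[
a+s(k+1)=2(1+|\lambda|/\lambda_k),
\]
so our hypothesis on the degrees implies that of Theorem~\ref{thm:fat}. Hence $\det Q_k-ah$ is ample on $B_Z$, the Grassmann bundle of $\OmZ|_{Z\cap\Lambda}$. On $\Fl_\lambda|_{Z\cap\Lambda}$ write
\[
L_\lambda=\sum_{i<k}(\lambda_i-\lambda_{i+1})(\det Q_i+2ih)+\lambda_k(\det Q_k-ah).
\]
The first sum is nef, because $\OmZ(2)$ is globally generated, and it is relatively ample over $B_Z$. The last term is the pull-back of an ample class on $B_Z$. So $L_\lambda$ is ample on $\Fl_\lambda|_{Z\cap\Lambda}$, and Lemma~\ref{lem:upper} shows that it is $q$-ample on $\Fl_\lambda$.

(2) A germ of curve $f$ at $x\in X$ with $f'(0)\ne0$ defines a surjection $\cJ^k_{X,x}\to(t)/(t^{k+1})$. Let $\Curv_k(X)$ be the closure of the set of these quotients in the Grassmann bundle of $\cJ^k_X$. It is a locally trivial fibration over $X$, with irreducible fibres of dimension $k(\dim X-1)$. Its points are fat points of length $k+1$, since being an ideal is a closed condition on the kernel.

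Up to a constant factor, the Pl\"ucker coordinates of the quotient defined by $f$ are the Wronskians evaluated at $f$. The kernel of $\Sym^r\Lambda^k\cJ^k_X\to\cW_{k,r}$ therefore consists of the forms which vanish on $\Curv_k(X)$. It follows that $\Curv_k(X)=\operatorname{Proj}\bigoplus_r\cW_{k,r}$, with $\cO(1)=\det\cQ$. In particular the projection $\pi$ to $X$ satisfies $R\pi_*\cO(r)=\cW_{k,r}$ for $r\gg0$.

Apply Theorem~\ref{thm:fat} to $B=\Curv_k(\PP^N)|_\Lambda$, which has dimension at most $N+k(N-1)\le\delta$, with $s=k+1$ and $a=0$. The required degree is at most $5(k+1)^4cN$. Since $\Curv_k(Z)|_{Z\cap\Lambda}\subset B_Z$, Lemma~\ref{lem:upper} shows that $\cO(1)$ is $q$-ample on $\Curv_k(Z)$, as required.
\end{proof}

\section{Arbitrary natural bundles}\label{sec:natural}

A natural bundle usually has composition factors with fewer rows than any of its irreducible quotients. For example, $E_{k,m}$ always contains $\Sym^m\Omega^1$. Passing to the graded bundle therefore loses too much. We use instead the fact that a linear form on $E$ is carried by a fat point, whose length is controlled by $\rho(E)$.

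\subsection{The fat point of a linear form}
Let $E$ be a natural bundle as in \S\ref{sec:conventions}, and write $\cJ=\cJ^\kappa_Z$. An element $\phi\in\cJ_x^{\oplus n}$ is the $\kappa$-jet of a map $(Z,x)\to(\CC^n,0)$. It induces a linear map $\phi^*\colon E_0\to E_{Z,x}$. For $\xi\in E_{Z,x}^*$, consider
\[
\Phi_\xi\colon\cJ_x^{\oplus n}\longrightarrow E_0^*,\qquad\phi\longmapsto\phi_*\xi:=\xi\circ\phi^* .
\]
This is a polynomial map, and its degree is bounded by an integer $p_0\ge1$ which depends only on $E$. Let $e_1,\dots,e_n$ be the standard basis of $\CC^n$. Define $I_\xi\subset\cJ_x$ to be the space of those $y$ for which the derivatives of $\Phi_\xi$ in the directions $ye_1,\dots,ye_n$ vanish identically. Thus $\phi_*\xi$ depends only on the components of $\phi$ modulo $I_\xi$.

\begin{lemma}\label{lem:support}
The subspace $I_\xi$ is an ideal of $\cO_{Z,x}/\fm_x^{\kappa+1}$. If $\xi\ne0$, its codimension in $\cJ_x$ is at least $\rho(E)$.
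\end{lemma}

\begin{proof}
Choose coordinates, so that $\xi\in E_0^*$ and $\cJ_x^{\oplus n}=\MM$. The Lie algebra of $\GG$ consists of the $\kappa$-jets of vector fields vanishing at $0$, and it acts on $E_0^*$. Let $\phi$ be a coordinate system and $\theta=\partial/\partial\phi_i$. To first order in $\varepsilon$,
\[
\phi+\varepsilon ye_i=\phi\circ(\mathrm{id}+\varepsilon y\theta).
\]
The derivative of $\Phi_\xi$ at $\phi$ in the direction $ye_i$ is therefore $\phi_*((y\theta)\cdot\xi)$. Now $\GG$ is dense in $\MM$. Moreover every germ of vector field which does not vanish at $0$ is a coordinate field, and such germs span all germs of vector fields. Hence $y\in I_\xi$ if and only if $(y\theta)\cdot\xi=0$ for every germ $\theta$. This condition defines an ideal.

The codimension of $I_\xi$ is the rank of a linear map depending linearly on $\xi$. It is thus lower semicontinuous, and it is $\GG$-invariant. Let $k$ be its minimum over all $\xi\ne0$. The lines on which this minimum is attained form a closed $\GG$-stable subset of the space of lines in $E_0^*$. By Borel's fixed point theorem, one of them, say $\CC\xi$, is fixed by a Borel subgroup of $\GG$. Then $\xi$ is fixed by $U$ and is a highest weight vector for $\GL_n$. It generates an irreducible submodule $\Gamma^\lambda\CC^n\subset E_0^*$, dual to an irreducible quotient of $E_0$. By density, every $\phi\in\MM$ acts on this submodule by $\Gamma^\lambda(d\phi_0)$.

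The image of $I_\xi$ in $\fm_x/\fm_x^2$ has codimension at most $k$. By adding elements of $I_\xi$ to the components of the identity map, we therefore obtain a jet $\phi$ with $\rk d\phi_0\le k$. For this jet,
\[
0\ne\xi=\phi_*\xi=\Gamma^\lambda(d\phi_0)\,\xi .
\]
So $\lambda$ has at most $k$ rows, and $k\ge\rho(E)$.
\end{proof}

\subsection{The amplitude}

\begin{proof}[Proof of Theorem~\ref{thm:natural}]
Put $\rho=\rho(E)$. The bundle $E_Z$ has a quotient $\Gamma^\lambda\OmZ$ with $\rho$ rows, so $\amp E_Z\ge n-\rho c$ by Proposition~\ref{prop:lower}. For the upper bound, fix a linear subspace $\Lambda\subset\PP^N$ of dimension $\min\{N,(\rho+1)c\}$. By Lemma~\ref{lem:upper} it suffices to prove that $E_Z|_{Z\cap\Lambda}$ is ample.

\emph{Step 1: choice of the degrees.}
Choose $a_0\ge0$ such that $\cJ^\kappa_{\PP^N}(a_0h)$ is globally generated, and put $a_1=p_0a_0$. Consider
\[
\cT=\bigoplus_{p=0}^{p_0-1}\Sym^p(\cJ^{\oplus n})\otimes\CC^n\otimes E_0 .
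\]
Since $\cJ$ is a quotient of $\cJ^\kappa_{\PP^N}|_Z$, the bundle $\cT(a_1h)$ is globally generated. Neither $a_1$ nor $R=\rk\cJ$ depends on $Z$.

For $\rho\le k\le R$, the fat points of length $k+1$ supported on $\Lambda$ form finitely many irreducible families $B$. Each satisfies $\dim x(B)\le(k+1)c$. By Theorem~\ref{thm:fat} there is $d_0=d_0(E,N)$ such that, for general $Z$ with degrees at least $d_0$, the class
\begin{equation}\label{eq:allfat}
u-R(a_1+1)h\quad\text{is ample on each of these }B_Z .
\end{equation}

\emph{Step 2: degrees on curves.}
Define a bundle map $\Psi\colon E_Z^*\otimes\cT\to\cJ^*$ as follows. It sends $\xi\otimes\phi^p\otimes e_i\otimes P$ to the linear form whose value on $y$ is the part of degree $p$ in $\phi$ of $(\partial_{ye_i}\Phi_\xi)(\phi)(P)$. By the definition of $I_\xi$,
\[
\Psi(\xi\otimes\cT_x)=I_\xi^\perp .
\]

Let $C$ be a smooth projective curve with a morphism to $\PP(E_Z|_{Z\cap\Lambda})$. Let $\cL$ be the pull-back of $\cO(1)$, so that $\cL^{-1}$ is a subbundle of $E_Z^*|_C$. Let $Q^*\subset\cJ^*|_C$ be the saturation of $\Psi(\cL^{-1}\otimes\cT)$. By Lemma~\ref{lem:support}, its rank $k$ satisfies $\rho\le k\le R$. By the same lemma, the kernel of $\cJ|_C\to Q$ is an ideal at the general point of $C$, and hence at every point.

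The algebra $\cO_C\oplus Q$ thus defines a flat family of fat points of length $k+1$, contained in $Z$ and supported on $\Lambda$. We obtain a morphism from $C$ to one of the sets $B_Z$, under which $\cQ$ pulls back to $Q$. By \eqref{eq:allfat},
\[
\deg Q\ge R(a_1+1)\deg_Ch .
\]
On the other hand $Q^*\otimes\cL(a_1h)$ receives a generically surjective map from $\cT(a_1h)|_C$, so its degree is nonnegative:
\[
k\,(\deg\cL+a_1\deg_Ch)\ge\deg Q .
\]
As $k\le R$, the two inequalities give $\deg\cL\ge\deg_Ch$.

We have shown that $\cO(1)-h$ is nef on $\PP(E_Z|_{Z\cap\Lambda})$. Since $\cO(1)+th$ is ample for large $t$, the bundle $\cO(1)$ is ample there.
\end{proof}

\subsection{Invariant jet differentials}

\begin{lemma}\label{lem:rho}
If $n\ge2$, $k\ge2$ and $m\ge3$, then $\rho(E_{k,m})\ge2$.
\end{lemma}

\begin{proof}
Suppose that $\psi\colon E_{k,m}\to\Sym^p\Omega^1$ is a surjection of natural bundles, with $p\ge0$. Then $\psi$ is nonzero on the space of weight $(p,0,\dots,0)$ for the diagonal torus, which consists of invariants involving only the component $f_1$. Reparametrising so that $f_1(t)=t$, one sees that such an invariant is a multiple of $(f_1')^m$. Hence $p=m$ and $\psi((f_1')^m)\ne0$.

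The invariant $P=(f_1')^{m-3}(f_1'f_2''-f_2'f_1'')$ has degree $m-1$ under homotheties, so $\psi(P)=0$. For $\phi(x)=(x_1,x_2+x_1^2,x_3,\dots,x_n)$ one has $\phi^*P=P+2(f_1')^m$. Therefore $\psi((f_1')^m)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jets}]
(1) By \cite[\S7]{Div26}, the natural bundle $E_{3,5p}$ has the quotient $\Gamma^{(2p,p)}\Omega^1$. With Lemma~\ref{lem:rho} this gives $\rho(E_{3,5p})=2$, and Theorem~\ref{thm:natural} applies.

(2) The vanishing for $i<n-kc$ is Lemma~\ref{lem:lower}(3). For $k\le3$, the algebra $\bigoplus_mE_{k,m}$ is generated in weights $1,3,5,6$ (\cite{Dem97,Rou06a}; see \cite[\S7]{Div26} for arbitrary dimension). Every generator has a power of weight $30$, so this algebra is a finite module over the symmetric algebra of $E_{k,30}$. For $0\le j<30$, the graded module $\bigoplus_rE_{k,30r+j}T^*_Z$ thus defines a coherent sheaf $\cF_j$ on $\PP(E_{k,30}T^*_Z)$, with
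\[
R\pi_*\cF_j(r)=E_{k,30r+j}T^*_Z\qquad\text{for }r\gg0 .
\]
By Lemma~\ref{lem:rho} and Theorem~\ref{thm:natural}, $E_{k,30}T^*_Z$ is $q$-ample. Applying this to the sheaves $\cF_j\otimes\pi^*F$ gives the vanishing for $i>q$.
\end{proof}

\section{Final remarks}\label{sec:final}

We end by examining the two hypotheses of Theorem~\ref{thm:main}, large degree and genericity, and by indicating the limits of the results.

\begin{proposition}[The quadratic order is optimal]\label{prop:optimal}
For every $q\ge0$ there is $\varepsilon_q>0$ with the following property. If $N=2c+q$, if all the degrees of $Z$ are equal to $d$, and if $\OmZ$ is $q$-ample, then $d\ge\varepsilon_qN^2$.
\end{proposition}

\begin{proof}
Let $u$ be the tautological class on $\PP(\OmZ)$, and put
\[
v(\tau)=(-1)^q\,\big(u+(1-\tau)h\big)^{2n-1}/\deg Z .
\]
Let $0<\tau\le1$ be rational. If $\tau<1$, then $u+(1-\tau)h$ is the sum of a positive multiple of $u$ and an ample class. So in all cases it is $q$-ample \cite[Thm.~8.3]{Tot13}. By Lemma~\ref{lem:lower}(1), its large integral multiples have no cohomology in degrees below $q$ either. Riemann--Roch gives $v(\tau)\ge0$.

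The direct image on $Z$ of $\sum_j(u+h)^j$ is
\[
c(T_Z(-1))^{-1}=(1-h)\big(1+(d-1)h\big)^c .
\]
Expanding $((u+h)-\tau h)^{2n-1}$ and using $n=c+q$, we obtain
\[
v(\tau)=(d-1)^c\left[\tau^q\,\varphi_q\Big(\frac{\tau}{d-1}\Big)+\tau^{q-1}\varphi_{q-1}\Big(\frac{\tau}{d-1}\Big)\right],
\]
where
\[
\varphi_p(y)=\sum_{j\ge0}\binom cj\binom{2n-1}{p+j}(-y)^j .
\]
Fix $p\ge-1$ and $z>0$, and let $c\to\infty$. By dominated convergence,
\[
(2n)^{-p}\,\varphi_p\Big(\frac{z^2}{8cn}\Big)\longrightarrow\sum_{j\ge\max\{0,-p\}}\frac{(-z^2/4)^j}{j!\,(p+j)!}=\Big(\frac2z\Big)^pJ_p(z),
\]
where $J_p$ is the Bessel function. For $z\to\infty$ one has
\[
\sqrt{\pi z/2}\;J_p(z)=\cos(z-p\pi/2-\pi/4)+o(1).
\]
We can therefore choose a rational $z>0$, depending only on $q$, at which $J_q$ and $J_{q-1}$ are both negative.

For $c$ large in terms of $q$, it follows that $v(\tau)<0$ at $\tau=(d-1)z^2/(8cn)$. This $\tau$ must then exceed $1$, so $d>8cn/z^2$. The finitely many smaller values of $c$ are absorbed in the choice of $\varepsilon_q$.
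\end{proof}

\begin{remark}[Genericity is needed]
Let $2\le c\le N/2$. Take for the first hypersurface a cone over a smooth hypersurface of $\PP^{N-1}$, with vertex $[1:0:\dots:0]$, and take the others general. Then $Z$ is smooth and misses the vertex. The derivatives $\partial/\partial x_0$ of the other $c-1$ equations vanish on a subvariety of $Z$ of dimension at least $N-2c+1$. Along it, contraction with $\partial/\partial x_0$ maps $\OmZ$ onto $\cO(-1)$. Hence $\amp\OmZ>N-2c$, however large the degrees are.
\end{remark}

\begin{remark}[Other ambient varieties]
The bound in Theorem~\ref{thm:fat} involves $\dim B$ and not $N$. Let $X\subset\PP^N$ be any smooth variety, and let $X'$ be its intersection with $c<\dim X$ general hypersurfaces of degrees at least $80c\dim X$. Put $q=\max\{\dim X-2c,0\}$. Applying the proof of Theorem~\ref{thm:main} to $B=\PP(\Omega^1_X|_{X\cap\Lambda})$, with $\Lambda$ general of codimension $q$, shows that $\Omega^1_{X'}$ is $q$-ample.
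\end{remark}

\begin{remark}[What is not decided here]
Proposition~\ref{prop:optimal} concerns a fixed value of $N-2c$. When $N-2c$ is comparable with $N$, we do not know the optimal degree in Theorem~\ref{thm:main}. Also, Theorem~\ref{thm:natural} reduces the amplitude of $E_{k,m}T^*_Z$ to the integer $\rho(E_{k,m})$. Computing it is a finite problem of linear algebra for each $(n,k,m)$, but we give no closed formula.
\end{remark}

\end{document}
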